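\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb}

\newcommand{\stm}[2]{\par\bigskip\noindent{\bf #1} {\em #2}\par}
\newcommand{\pf}[1][Proof.]{\par\bigskip\noindent{\bf {\em #1}} }
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Supramenable Groups with Positive Avez Entropy]{Supramenable Groups with Positive Avez Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated supramenable group on which every finitely supported generating random walk has positive entropy, and hence a non-trivial Poisson boundary. This settles a question raised by Voiculescu in connection with the Macaev norm. In every Cayley graph of the group the simple random walk has positive speed, although every subgraph is amenable. Such groups occur as quotients of every non-elementary virtually special hyperbolic group, with an arbitrarily small loss of entropy. We also show that a solvable normal subgroup of a supramenable group never contributes to the entropy.
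\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

A group is supramenable if each of its non-empty subsets has measure one for some invariant finitely additive measure. The notion is due to Rosenblatt \cite{Ros}, who showed that it follows from subexponential growth. Subexponential growth also forces the Avez entropy \cite{Av} of finitely supported random walks to vanish, which is equivalent to the triviality of their Poisson boundaries \cite{KV}. Voiculescu found a condition involving the Macaev norm, $k_\infty^-(\lambda(K))=0$, which implies both zero entropy \cite{V93} and supramenability \cite{V16}. In Remark~3.1 of \cite{V16} he asked whether the condition is equivalent to supramenability, and raised the possibility of a supramenable group with a finitely supported random walk of positive entropy.

We show that such groups exist. Moreover the entropy can be made positive for all finitely supported generating measures at once, and for the simple random walk it can be as close as we wish to that of the free group. Positive entropy implies exponential growth, so these groups also show that the converse of Rosenblatt's theorem fails (see \cite{CGH}, \cite{KMR}, \cite{Kr} for that question, and \cite{BS} for its form for Cayley graphs). Positive entropy is, however, a much stronger property: there are groups of exponential growth on which all finitely supported walks have zero entropy \cite{BE}.

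By a theorem of Kellerhals, Monod and R{\o}rdam \cite{KMR}, the task is to destroy all Lipschitz binary trees while keeping the entropy. The main observation is that, in a cubulated hyperbolic group, a tree always has a branch which avoids a sufficiently sparse periodic family of hyperplanes. That branch stays near a quasiconvex subgroup of infinite index, so making the subgroup finite destroys the tree. The random walk does not stay near such a subgroup, and loses little.

To make the subgroup finite we use the induction on height of Agol, Groves and Manning (\cite{AGM09}, \cite{Ag}) and Wise's malnormal special quotient theorem \cite{W}. We add an estimate showing that long Dehn fillings almost preserve entropy. The corresponding fact for growth rates is due to Yang \cite{Y}; for continuity of entropy in the measure, on a fixed group, see \cite{EK}, \cite{Si}. Amenable limits of hyperbolic groups were constructed earlier, in a different way, in \cite{OOS}.

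Section~\ref{sec2} contains the main result and its proof. Section~\ref{sec3} gives the consequences for the Macaev norm and for Cayley graphs, and ends with a remark on what remains open. In Section~\ref{sec4} we prove a result in the opposite direction, which shows that lamplighter constructions over groups of subexponential growth cannot give such examples.

\section{The main result}
\label{sec2}

Groups will be finitely generated, with a finite symmetric generating set $K$ and word length $|\ |$. Quotients are generated by the image of $K$. By $T$ we denote the rooted binary tree, in which the children of $x$ are $x0$ and $x1$. A {\em ray} is a sequence $x_0,x_1,\dots$ which starts at the root and in which each term is a child of the preceding one. A {\em $j$-tree} in $G$ is an injective map $\rho:T\to G$ such that
\[
|\rho(x)^{-1}\rho(xi)|\le j\qquad (x\in T,\ i=0,1).
\]
Left translates of $j$-trees are $j$-trees, and a $j$-tree in a quotient of $G$ lifts to a $j$-tree in $G$.

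A group is supramenable if and only if it contains no $j$-tree for any $j$. Indeed, by Theorem~1.1 of \cite{KMR} a non-supramenable group receives an injective Lipschitz map from ${\mathbb F}_2$, which we may restrict to the positive words. Conversely, for a $j$-tree the maps $\rho(x)^{-1}\mapsto\rho(xi)^{-1}$, $i=0,1$, are piecewise translations of $\rho(T)^{-1}$ onto two disjoint subsets of itself.

If $\mu$ is a finitely supported probability measure on $G$ and $H$ denotes Shannon entropy, the Avez entropy is
\[
h(G,\mu)=\lim_n \frac1n H(\mu^{*n})=\inf_n\frac1n H(\mu^{*n}).
\]
The image of $\mu$ in a quotient is again written $\mu$. We call $\mu$ {\em admissible} if its support is finite and generates $G$ as a semigroup. On a non-amenable group admissible measures have positive entropy \cite{KV}. A {\em compact family} is a non-empty compact set of admissible measures supported in a common finite set.

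Let ${\mathcal C}$ be the class of non-elementary hyperbolic groups which are virtually special, that is, which have a finite index subgroup that is the fundamental group of a compact special cube complex \cite{HW}. It contains the free groups ${\mathbb F}_r$, $r\ge2$, and by \cite{Ag} all non-elementary hyperbolic groups which act properly and cocompactly on a CAT(0) cube complex.

\stm{Theorem 2.1.}{Let $\Gamma\in{\mathcal C}$, let ${\mathcal M}$ be a compact family on $\Gamma$ and let $0<\varepsilon<1$. Then $\Gamma$ has a quotient $G$ such that
\begin{itemize}
\item[(a)] $G$ is supramenable;
\item[(b)] $h(G,\mu)\ge(1-\varepsilon)h(\Gamma,\mu)$ for all $\mu\in{\mathcal M}$;
\item[(c)] $h(G,\mu)>0$ for every finitely supported probability measure $\mu$ whose support generates $G$;
\item[(d)] $G$ is a residually finite torsion group.
\end{itemize}}

\bigskip
We first state the results about a group $\Gamma\in{\mathcal C}$ which will be quoted.

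A {\em peripheral family} is a finite family $P_1,\dots,P_m$ of infinite quasiconvex subgroups of infinite index such that $P_i\cap gP_lg^{-1}$ is finite unless $i=l$ and $g\in P_i$. A {\em filling} is the quotient of $\Gamma$ by the normal closure of finite index normal subgroups $N_i\triangleleft P_i$. A statement holds for {\em long} fillings if it holds whenever the $N_i$ miss a certain finite subset of $\Gamma\setminus\{e\}$.

The {\em height} of a subgroup $Q$ is the largest number of distinct cosets $g_iQ$ for which $\bigcap g_iQg_i^{-1}$ is infinite. It is $0$ exactly when $Q$ is finite, and it is finite when $Q$ is quasiconvex \cite{GMRS}. The height of a finite index subgroup of an infinite group equals its index.

\begin{itemize}
\item[F.1.] (\cite{HW}) Every quasiconvex subgroup of $\Gamma$ is an intersection of finite index subgroups. In particular $\Gamma$ is residually finite.
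\item[F.2.] (\cite{W}; see also \cite{AGM16}) For every peripheral family there are finite index subgroups $P_i'\le P_i$ such that all fillings with $N_i\le P_i'$ are hyperbolic and virtually special.
\item[F.3.] (Appendix to \cite{Ag}, extending \cite{AGM09}) Let $Q$ be a quasiconvex subgroup of infinite index and height $k\ge1$. There are a peripheral family and finite index subgroups $P_i''\le P_i$ such that, in all long fillings with $N_i\le P_i''$, the image of $Q$ is quasiconvex and has height less than $k$. (The family is the one induced by the malnormal core of $Q$. The $P_i''$ ensure that the filling is a $Q$-filling in the sense of those papers.)
\item[F.4.] (\cite{Bo}, \cite{GM}, \cite{Os} and Proposition~2.3 of \cite{AGM09}) The cusped graph $X$ of a peripheral family is a locally finite hyperbolic graph whose vertex set contains $\Gamma$. Left translation extends to a non-elementary action of $\Gamma$ on $X$. There is $\delta$ such that $X$, and its quotients by the kernels of all long fillings, are $\delta$-hyperbolic.
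\item[F.5.] (Theorem~1.1 of \cite{MT}) For an admissible measure on $\Gamma$ the random walk converges almost surely to a point of the Gromov boundary of $X$, and the law of the limit has no atoms.
\end{itemize}

The first lemma finds a ray which avoids sparse sets of vertices. Its proof is the weight argument of Miller \cite{Mi}. Fix $n_*$ such that
\[
\theta=\sum_{n\ge n_*}(2\sqrt2/3)^n\le 1/4 .
\]

\stm{Lemma 2.1.}{For $x\in T$ and $n\ge n_*$ let $B(x,n)$ be a set of at most $2^{n/2}$ descendants of $x$ at distance $n$ from $x$. Then there is a ray such that $x_{s+n}\notin B(x_s,n)$ for all $s\ge0$ and $n\ge n_*$.}

\pf For $z\in T$ let $\Phi(z)$ be the sum of $(2/3)^{\operatorname{dist}(z,y)}$ over all triples $(x,n,y)$ such that $y\in B(x,n)$ and $z$ lies on the path from $x$ to $y$, endpoints included. At the root $\Phi\le\theta$.

Suppose $\Phi(z)<1$. Then no triple has $y=z$. So each triple counted for $z$ is counted for exactly one child of $z$, with its weight multiplied by $3/2$. The other triples counted for a child $zi$ have $x=zi$ and contribute at most $\theta$. Hence some child has $\Phi(zi)\le\frac34\Phi(z)+\theta<1$. We get a ray along which $\Phi<1$, and this ray has the required property.\qed

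\stm{Lemma 2.2.}{Let $\Gamma\in{\mathcal C}$ and $j\ge1$. There are a quasiconvex subgroup $Q$ of infinite index and a finite set $F\subset\Gamma$ such that every $j$-tree in $\Gamma$ has a left translate which maps some ray into $QF$.}

\pf Let $\Gamma^0$ be a finite index subgroup which acts freely and cocompactly on a CAT(0) cube complex. Let $V$ be the vertex set with the edge-path metric $d$, and let $\pi:\Gamma\to V$ be a $\Gamma^0$-equivariant quasi-isometry. Thus the $1$-skeleton is hyperbolic.

For a hyperplane $w$, let $\hat w$ be the set of endpoints of the edges dual to $w$. This set is convex, and the point of $\hat w$ nearest to $v\in V$ lies on a geodesic from $v$ to any given point of $\hat w$. Hence it also lies on a geodesic from $v$ to any given vertex on the other side of $w$.

We begin with the constants. Choose $J$ so that $d(\pi g,\pi g')\le J$ when $|g^{-1}g'|\le j$. Let $b(t)$ be the largest number of elements of $\Gamma$ which $\pi$ maps into one ball of radius $t$. Since $b$ grows at most exponentially, there are $c>0$ and $n_0\ge n_*$ with $b(cn)\le2^{n/2-1}$ for $n\ge n_0$. Consider sequences $(v_s)$ in $V$ such that
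\begin{equation}\label{qg}
d(v_s,v_{s+1})\le J,\qquad d(v_s,v_{s+n})>cn\quad\text{for } n\ge n_0 .
\end{equation}
By the Morse lemma there is $D$ such that, for each such sequence, every geodesic from $v_s$ to $v_t$ lies within distance $D$ of $\{v_s,\dots,v_t\}$. Choose $n_1\ge n_0$ with $b(D)\le2^{n_1/2-1}$ and put
\[
r=J(n_1+1)+D .
\]

Next we choose the hyperplanes. The complex is unbounded and finite dimensional. By Ramsey's theorem long geodesics cross long chains of pairwise disjoint hyperplanes, and the middle hyperplane of such a chain has distant vertices on both sides. As there are finitely many orbits of hyperplanes, some hyperplane $w$ has, on each side, vertices arbitrarily far from $\hat w$. Choose $g_0\in\Gamma$ with $d(\pi g_0,\hat w)>r$ and put $R=r+d(\pi g_0,\hat w)>2r$.

The stabilizer $P$ of $w$ in $\Gamma^0$ acts cocompactly on $\hat w$, so it is quasiconvex. The $g\in\Gamma^0$ with $d(g\hat w,\hat w)\le R$ form finitely many double cosets $PgP$. By F.1 there is a finite index subgroup $N\le\Gamma^0$ which contains $P$ and meets no other of these double cosets. Then $d(\hat w',\hat w'')>R$ for distinct $w',w''\in Nw$. In particular, each vertex is within distance $r$ of at most one $\hat w'$ with $w'\in Nw$, and $\pi g_0$ is within distance $r$ of none.

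Let $Y$ be the set of vertices which are not separated from $\pi g_0$ by any hyperplane in $Nw$, and let $Q$ be its stabilizer in $N$. The set $Y$ is convex, and its $N$-translates are equal or disjoint. Since $N$ has finitely many orbits on $V$ and on $\Gamma$, it follows that $Q$ acts cocompactly on $Y$ and that $\pi^{-1}(Y)=QF$ with $F$ finite. Thus $Q$ is quasiconvex. It has infinite index, because $Y$ lies on one side of $w$ and so is not coarsely dense in $V$.

Now let $\rho$ be a $j$-tree, translated so that the root goes to $g_0$, and put $\sigma=\pi\circ\rho$. If $d(\sigma x,\hat w')\le r$ for some $w'\in Nw$, let $p(x)$ be the point of $\hat w'$ nearest to $\sigma x$. Let $B(x,n)$ consist of the descendants $y$ of $x$ at distance $n$ for which one of the following holds:
\begin{itemize}
\item[(i)] $n\ge n_0$ and $d(\sigma x,\sigma y)\le cn$;
\item[(ii)] $n\ge n_1$, the point $p(x)$ is defined, and $d(p(x),\sigma y)\le D$.
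\end{itemize}
Since $\rho$ is injective, $|B(x,n)|\le2^{n/2}$. Take the ray given by Lemma~2.1 and put $v_s=\sigma x_s$. By (i), the sequence $(v_s)$ satisfies \eqref{qg}.

We claim that it stays in $Y$. Otherwise let $t$ be the first time with $v_t\notin Y$, and let $w'\in Nw$ separate $v_t$ from $Y$. Then $d(v_{t-1},\hat w')\le J\le r$. Let $s<t$ be the first time with $d(v_s,\hat w')\le r$. We have $s\ge1$, so
\[
d(v_s,p(x_s))>r-J=Jn_1+D .
\]
Since $w'$ separates $v_s$ from $v_t$, the point $p(x_s)$ lies on a geodesic between them. Hence $d(p(x_s),v_u)\le D$ for some $s\le u\le t$. The last display gives $u-s>n_1$, so $x_u\in B(x_s,u-s)$ by (ii), a contradiction. Therefore $\rho(x_s)\in\pi^{-1}(Y)=QF$ for all $s$.\qed

\stm{Lemma 2.3.}{Let $\Gamma\in{\mathcal C}$ be given with a peripheral family, a compact family ${\mathcal M}$ and $0<\varepsilon<1$. There is a finite subset of $\Gamma\setminus\{e\}$ such that every filling $\bar\Gamma$ whose kernel misses this set satisfies
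\[
h(\bar\Gamma,\mu)\ge(1-\varepsilon)h(\Gamma,\mu)\qquad(\mu\in{\mathcal M}).
\]}

\pf For $g\in\Gamma$ let $\|g\|$ be the distance from $e$ to $g$ in the cusped graph. On a filling we use the quotient length, which is the minimum of $\|\ \|$ over the preimages. These lengths are integer valued and have finite balls. Put
\[
(g|g')=\tfrac12(\|g\|+\|g'\|-\|g^{-1}g'\|).
\]
By F.4, in $\Gamma$ and in all long fillings we have, with one constant $\delta$,
\begin{equation}\label{hyp}
(g|g'')\ge\min\{(g|g'),(g'|g'')\}-\delta .
\end{equation}
Let $B$ be a finite set supporting all measures in ${\mathcal M}$, and let $\kappa=\max_{g\in B}\|g\|$.

Fix $\mu_0\in{\mathcal M}$ and put $h_0=h(\Gamma,\mu_0)>0$. Choose $\eta>0$ with $\eta\log|B|<\varepsilon h_0/2$. By F.5, two independent walks driven by the reflection of $\mu_0$ converge almost surely to distinct boundary points, so their Gromov products stay bounded. Hence there is $C>0$ such that, for $\mu=\mu_0$ and every $n$, independent elements $Z,Z'$ of law $\mu^{*n}$ satisfy
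\begin{equation}\label{two}
{\mathbb P}\big((Z^{-1}|Z'^{-1})>C-\delta\big)<\eta^2 .
\end{equation}
Let $M$ be the number of $g\in\Gamma$ with $\|g\|\le2C+2\delta$. Since $H(\mu_0^{*n})\ge nh_0$, we can fix $n$ so large that, for $\mu=\mu_0$,
\begin{equation}\label{err}
\log\big(2M(\kappa n+1)\big)+\eta n\log|B|<\varepsilon H(\mu^{*n}).
\end{equation}
For this $n$, both \eqref{two} and \eqref{err} hold for all $\mu$ in a neighbourhood of $\mu_0$ in ${\mathcal M}$. By compactness it suffices to treat such $\mu$.

Consider a long filling whose kernel contains no $g\ne e$ with $\|g\|\le4\kappa n$. The quotient map then preserves the lengths of elements of length at most $2\kappa n$. So $H(\mu^{*n})$ and the probability in \eqref{two} are unchanged in $\bar\Gamma$, where we now work. By \eqref{hyp} and \eqref{two}, for each fixed $y\in\bar\Gamma$,
\[
{\mathbb P}\big((Z^{-1}|y)>C\big)^2\le{\mathbb P}\big((Z^{-1}|Z'^{-1})>C-\delta\big)<\eta^2 .
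\]
Let $U$ have law $\mu^{*mn}$ and be independent of $Z$, and put $W=ZU$. Since $(Z|W)+(Z^{-1}|U)=\|Z\|$, with probability at least $1-\eta$ the element $Z$ lies in
\[
E(W)=\{z : \|z\|\le\kappa n,\ (z|W)\ge\|z\|-C\}.
\]
If $z,z'\in E(W)$ have the same length, \eqref{hyp} gives $\|z^{-1}z'\|\le2C+2\delta$. Balls in $\bar\Gamma$ are images of balls in $\Gamma$, so $|E(W)|\le M(\kappa n+1)$. Conditioning on whether $Z\in E(W)$ and using \eqref{err}, we get
\[
H(Z\mid W)\le\log2+\log\big(M(\kappa n+1)\big)+\eta\log|B|^n\le\varepsilon H(Z).
\]
On the other hand $H(W)+H(Z\mid W)=H(Z,W)=H(Z)+H(U)$. Therefore $H(W)-H(U)\ge(1-\varepsilon)H(Z)$ for every $m$. Summing over $m$ gives
\[
h(\bar\Gamma,\mu)\ge(1-\varepsilon)H(Z)/n\ge(1-\varepsilon)h(\Gamma,\mu).
\]
\qed

\stm{Lemma 2.4.}{Let $\Gamma\in{\mathcal C}$, let $Q$ be a quasiconvex subgroup of infinite index and $\Gamma'$ a normal subgroup of finite index. Let ${\mathcal M}$ be a compact family and $0<\varepsilon<1$. Then $\Gamma$ has a quotient $\bar\Gamma\in{\mathcal C}$, with kernel contained in $\Gamma'$, in which $Q$ has finite image and
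\[
h(\bar\Gamma,\mu)\ge(1-\varepsilon)h(\Gamma,\mu)\qquad(\mu\in{\mathcal M}).
\]}

\pf We use induction on the height $k$ of $Q$. If $k=0$, take $\bar\Gamma=\Gamma$.

Let $k\ge1$ and take the peripheral family of F.3. By F.1 we may shrink $\Gamma'$ so that $[\Gamma:Q\Gamma']\ge k$, and so that $\Gamma'$ misses the finite sets required by F.3 and by Lemma~2.3 with $\varepsilon/2$. Let $N_i$ be the normal core in $P_i$ of $P_i'\cap P_i''\cap\Gamma'$, and let $\Gamma_1$ be the resulting filling. Its kernel lies in $\Gamma'$.

By F.2, $\Gamma_1$ is hyperbolic and virtually special. By Lemma~2.3, $h(\Gamma_1,\mu)\ge(1-\varepsilon/2)h(\Gamma,\mu)>0$ for $\mu\in{\mathcal M}$. So $\Gamma_1$ has exponential growth, and $\Gamma_1\in{\mathcal C}$.

By F.3 the image $Q_1$ of $Q$ is quasiconvex of height less than $k$. Its index is at least $k$. If the index were finite it would equal the height, so it is infinite. Now apply the induction hypothesis to $\Gamma_1$, $Q_1$, the images of $\Gamma'$ and ${\mathcal M}$, and $\varepsilon/2$.\qed

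\pf[Proof of Theorem 2.1.] Enumerate $\Gamma$ as $\gamma_1,\gamma_2,\dots$. We construct successive quotients
\[
\Gamma=\Gamma_1\to\Gamma_2\to\cdots
\]
in ${\mathcal C}$. Suppose $\Gamma_j$ has been constructed. Let ${\mathcal M}_j$ consist of the image of ${\mathcal M}$ together with all probability measures $\mu$ on the ball of radius $j$ in $\Gamma_j$ such that
\[
\sum_{i=1}^j\mu^{*i}(s)\ge1/j\qquad(s\in K).
\]
This is a compact family. Choose a finite index normal subgroup $\Gamma_j'$ which contains no non-trivial element of length at most $j$ and, if $j>1$, lies in the image of $\Gamma_{j-1}'$. Let $Q_j$ and $F_j$ be given by Lemma~2.2 for $\Gamma_j$ and $j$.

Apply Lemma~2.4 to $Q_j$. In the resulting group apply it again to the cyclic subgroup generated by the image of $\gamma_j$, which is quasiconvex and of infinite index. Both times use the images of $\Gamma_j'$ and ${\mathcal M}_j$, and the constant $2^{-j-1}\varepsilon$. We obtain $\Gamma_{j+1}\in{\mathcal C}$, with kernel in $\Gamma_j'$, in which $Q_j$ has finite image, $\gamma_j$ has finite order, and
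\begin{equation}\label{loss}
h(\Gamma_{j+1},\mu)\ge(1-2^{-j}\varepsilon)\,h(\Gamma_j,\mu)\qquad(\mu\in{\mathcal M}_j).
\end{equation}
Let $G$ be the direct limit.

Suppose $G$ contains a $j$-tree, and lift it to $\Gamma_j$. By Lemma~2.2 a translate of the lift maps a ray into $Q_jF_j$. The image of $Q_jF_j$ in $G$ is finite, while the ray is mapped injectively to $G$. This contradiction proves (a).

The group $G$ is a torsion group. By the choice of the $\Gamma'_j$, each $\Gamma_j/\Gamma_j'$ is a quotient of $G$, and the non-trivial elements of $G$ of length at most $j$ survive in it. This proves (d).

Let $\mu$ be a finitely supported measure on $\Gamma$. For fixed $n$, the entropy of $\mu^{*n}$ in $G$ equals its entropy in $\Gamma_j$ for all large $j$. Hence $h(G,\mu)\ge\inf_jh(\Gamma_j,\mu)$. If the image of $\mu$ lies in ${\mathcal M}_j$ for all $j\ge j_0$, then \eqref{loss} gives
\[
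h(G,\mu)\ge(1-\varepsilon)h(\Gamma_{j_0},\mu)>0 .
\]
With $j_0=1$ this is (b). Finally, a finitely supported measure whose support generates the torsion group $G$ is admissible. Lift it to a finitely supported measure on $\Gamma$. The finitely many relations which express the elements of $K$ as products of elements of the support hold in $\Gamma_j$ for large $j$. So the lift lies in ${\mathcal M}_j$ for all large $j$, and (c) follows.\qed

\section{The Macaev norm and other reformulations}
\label{sec3}

In this section $G$ is a group given by Theorem~2.1, and $K$ is any finite symmetric generating set of $G$.

For a finitely supported function $f$ on $G$, the Macaev norm is $|f|_\infty^-=\sum_k f^*(k)/k$, where $f^*$ is the decreasing rearrangement of $|f|$. Let $\lambda$ be the left regular representation. The invariant $k_\infty^-(\lambda(K))$ is the obstruction to the existence of quasicentral approximate units for $\lambda(K)$ in the corresponding operator norm. It is positive exactly when
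\[
\inf\Big\{\max_{g\in K}|\lambda(g)f-f|_\infty^- \ :\ f\text{ finitely supported},\ f(e)=1\Big\}>0 ,
\]
and it is positive whenever some finitely supported measure has positive entropy (\cite{V93}; see Section~3 of \cite{V16}). Thus the converse of Corollary~2.1 of \cite{V16} fails, for the reason envisaged there.

\stm{Corollary 3.1.}{The supramenable group $G$ has $k_\infty^-(\lambda(K))>0$, and every finitely supported generating random walk on $G$ has non-trivial Poisson boundary.}

\bigskip
The result can also be stated without mentioning measures on subsets.

\stm{Corollary 3.2.}{Every Cayley graph of $G$ has non-constant bounded harmonic functions, and its simple random walk has positive speed. Nevertheless every subgraph has Cheeger constant zero.}

\pf The first assertion follows from the entropy criterion \cite{KV}. The second follows from Guivarc'h's inequality $h\le\ell\log\omega$, where $\ell$ is the speed and $\omega$ the growth rate \cite{Gu}. The vertex set of a subgraph with positive Cheeger constant admits two injections into itself with disjoint images and bounded displacement \cite{CGH}. These are piecewise translations, which is impossible in a supramenable group.\qed

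\bigskip
Supramenability imposes no quantitative restriction on entropy or growth beyond those which come from the number of generators.

\stm{Corollary 3.3.}{For $r\ge2$ and $\varepsilon>0$ there is a supramenable quotient of ${\mathbb F}_r$ in which the image of the simple random walk on ${\mathbb F}_r$ has entropy at least $(1-\varepsilon)\frac{r-1}{r}\log(2r-1)$, and whose growth rate is at least $(2r-1)^{1-\varepsilon}$.}

\pf On ${\mathbb F}_r$ the simple random walk has speed $\frac{r-1}r$ and entropy $\frac{r-1}r\log(2r-1)$. Apply Theorem~2.1(b). The speed cannot increase in a quotient, so the bound on the growth rate follows from $h\le\ell\log\omega$.\qed

\bigskip
\noindent
{\bf Remark 3.1.} Some hypothesis on $\Gamma$ beyond hyperbolicity is needed in Theorem~2.1, since a group with property (T) has no infinite amenable quotient. Some restriction on the measures is needed for non-triviality of the boundary, since every amenable group carries a generating measure with trivial boundary \cite{KV}. The groups we construct are not finitely presented, because $G$ differs from every $\Gamma_j$. We do not know whether finitely presented examples exist.

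\section{Solvable normal subgroups}
\label{sec4}

The classical amenable groups with non-trivial boundary are lamplighter groups \cite{KV}, where the entropy is carried by an abelian normal subgroup; see \cite{EF} for a general study of such extensions. Bartholdi and Erschler (Section~7 of \cite{BE}) found Lipschitz trees in permutational wreath products whose inverted orbits satisfy a strong linearity condition. We show that entropy carried by a solvable normal subgroup always produces a tree.

\stm{Theorem 4.1.}{Let $G$ be supramenable, let $A$ be a solvable normal subgroup and let $\mu$ be a finitely supported probability measure on $G$. Then $h(G,\mu)=h(G/A,\mu)$.}

\bigskip
In particular, if $G$ is supramenable and $G/A$ has subexponential growth, then all finitely supported random walks on $G$ have zero entropy, whatever the growth of $G$. The variance estimate in Step~2 below is of the kind used for independent subadditive processes \cite{Ha}. The last step follows the random construction of tree codes \cite{Sc}.

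\pf Quotients of supramenable groups are supramenable, so by using the derived series we may assume that $A$ is abelian. We write $A$ additively and put $y\cdot a=yay^{-1}$. Assuming $h(G,\mu)>h(G/A,\mu)$, we construct a $j$-tree.

{\em Step 1: subset sums.} Replacing $\mu$ by a convolution power, we may assume that its image $\bar\mu$ in $G/A$ has $H(\bar\mu)<h(G,\mu)$. Write each $g$ in the support as $s(g)a(g)$, where $a(g)\in A$ and $s(g)$ depends only on $gA$. With $y_i=s(g_1)\cdots s(g_i)$ we have
\[
g_1\cdots g_n=\Big(\sum_{i=1}^ny_i\cdot a(g_i)\Big)y_n .
\]
For a word $u$ in the letters $s(g)^{\pm1}$, with partial products $e=y_0,\dots,y_{|u|}$, let $f_a(u)$ be $\log_2$ of the number of subset sums of the sequence $(y_i\cdot a)_i$. Let $u_n$ be the random word $s(g_1)\cdots s(g_n)$. Conditioning on the cosets $g_iA$ gives
\[
H(\mu^{*n})\le nH(\bar\mu)+(\log2)\sum_a{\mathbb E}f_a(u_n),
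\]
where $a$ runs over the finitely many values of $a(g)$. Each $f_a$ is subadditive under concatenation. Hence for some $a\ne0$, which we fix, $f=f_a$ satisfies
\[
\alpha=\inf_n{\mathbb E}f(u_n)/n=\lim_n{\mathbb E}f(u_n)/n>0 .
\]
Note that $1\le f(u)\le|u|+1$ and $f(u^{-1})=f(u)$. Also $f$ does not increase on passing to a subword, and does not decrease when a word $qq^{-1}$ is inserted.

{\em Step 2: words on which $f$ is small are rare.} We use the inequality $\Var(U+U')\le\frac32\Var U+3\Var U'$. Let $F_k=2^{-k}f(u_{2^k})$ and $m_k={\mathbb E}F_k$. By subadditivity $F_{k+1}=\frac12(F_k+F_k')-\xi_k$, where $F_k'$ is an independent copy of $F_k$ and $0\le\xi_k\le2$. Thus
\[
\Var F_{k+1}\le\tfrac34\Var F_k+6(m_k-m_{k+1}).
\]
So $\sum_k\Var F_k<\infty$, and the probabilities $\delta_k={\mathbb P}(F_k<\alpha/2)$ are summable. Fix $k_0$ with $\sum_{k\ge k_0}\delta_k\le1/20$.

We assign a weight $\Lambda(u)\ge|u|$ to each word of length $2^k$, $k\ge k_0$. For $k=k_0$ put $\Lambda(u)=|u|$. For a longer word with halves $u',u''$ put $\Lambda_0(u)=\Lambda(u')+\Lambda(u'')$. Call $u$ {\em regular} if
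\[
\Lambda_0(u)\le3|u|,\qquad f(u')\ge\alpha|u|/4,\qquad f(u'')\ge\alpha|u|/4 .
\]
Put $\Lambda(u)=\Lambda_0(u)$ if $u$ is regular, and $\Lambda(u)=\frac{11}{10}\Lambda_0(u)$ otherwise.

Let $e_k$ and $V_k$ be the mean and variance of $2^{-k}\Lambda(u_{2^k})$. At the next level this variable equals $M+W$, where $M$ has mean $e_k$ and variance $V_k/2$, while $W=M/10$ for irregular words and $W=0$ otherwise. Suppose $e_k\le2$. If $M>3$, then $M\le3(M-e_k)$ and $M-e_k>1$. The irregular words with $M\le3$ have probability at most $2\delta_k$. Therefore
\[
{\mathbb E}W\le\tfrac1{10}\big(\tfrac32V_k+6\delta_k\big),\qquad{\mathbb E}W^2\le\tfrac1{100}\big(\tfrac92V_k+18\delta_k\big),
\]
and $V_{k+1}\le\frac34V_k+3\,{\mathbb E}W^2\le\frac9{10}V_k+\delta_k$. Starting from $e_{k_0}=1$ and $V_{k_0}=0$, induction gives $\sum V_k\le1/2$ and $e_k\le9/8$ for all $k$. By Markov's inequality, $\Lambda(u_{2^k})>2^{k+1}$ has probability at most $1/8$. So for each $k\ge k_0$ there is a word $z_k$ of length $2^k$ with
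\[
\Lambda(z_k)\le2^{k+1},\qquad f(z_k)\ge\alpha2^{k-1}.
\]

{\em Step 3: a word on which $f$ is uniformly linear.} By induction on $\Lambda(u)$ we define words $D(u)$ with $|D(u)|\le\Lambda(u)$, obtained from $u$ by inserting words of the form $qq^{-1}$. If $|u|=2^{k_0}$, put $D(u)=u$. If $u$ is regular, or if $\Lambda_0(u)<80\cdot2^{k_0}$, put $D(u)=D(u')D(u'')$. Otherwise let $i\ge k_0$ be the largest integer with $2^i\le\Lambda_0(u)/80$, and put
\[
q=D(z_i),\qquad D(u)=qq^{-1}D(u')D(u'')qq^{-1}.
\]
In this case $\Lambda(z_i)\le\Lambda_0(u)/40$. So $q$ is already defined, $|D(u)|\le\Lambda(u)$, and $f(q)\ge\alpha\Lambda_0(u)/320\ge\alpha\Lambda(u)/400$.

Let $c=\min\{\alpha/400,\ 2^{-k_0}/80\}$. We claim that $f(v)\ge c|v|$ for all prefixes and suffixes $v$ of $D(u)$. This is clear if $|D(u)|\le80\cdot2^{k_0}$. For regular $u$, a prefix is either a prefix of $D(u')$, or contains $D(u')$ and so has $f\ge\alpha|u|/4\ge c\Lambda(u)$. In the remaining case a prefix is either a prefix of $q$, or contains $q$ and so has $f\ge c\Lambda(u)$. Suffixes are treated in the same way, and the claim follows by induction.

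Each $D(u)$ with $|u|>2^{k_0}$ is a product of at most six earlier words or their inverses. A subword either lies in one factor, or is a product of at most six prefixes and suffixes of factors. By induction, then, every subword $v$ of $D(u)$ has $f(v)\ge c|v|/6$. Since $|D(z_k)|\ge2^k$, K\"onig's lemma gives an infinite word $s_1s_2\cdots$ all of whose subwords satisfy this bound.

{\em Step 4: the tree.} Put $b_t=(s_1\cdots s_t)\cdot a$. For an interval $I$ of $n$ positive integers, the $b_t$ with $t\in I$ have at least $2^{cn/6-1}$ subset sums. Represent each sum by the subset $S\subset I$ with the least value of $\sum_{t\in S}2^t$. By the Sauer--Shelah lemma there is $c'>0$ such that, for large $n$, these representatives shatter a set $E\subset I$ with $|E|\ge c'n$.

Distinct subsets of $E$ have distinct sums. Otherwise there would be disjoint $E_1\ne E_2$ in $E$ with equal sums, where $E_1$ has the smaller value. In a representative with trace $E_2$ on $E$ we could then replace $E_2$ by $E_1$, contradicting minimality. Hence, for independent fair bits $\epsilon_t$, the sum $\sum_{t\in I}\epsilon_tb_t$ takes each value with probability at most $2^{-c'n}$.

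Fix $L$ so large that this holds for all $n\ge L$ and that $c'L\ge8$. Give each edge of $T$ between depths $i-1$ and $i$ its own independent fair bits $\epsilon_t$, for $(i-1)L<t\le iL$. For $x$ at depth $i$ put
\[
\rho(x)=s_1a^{\epsilon_1}s_2a^{\epsilon_2}\cdots s_{iL}a^{\epsilon_{iL}}=\Big(\sum_{t\le iL}\epsilon_tb_t\Big)s_1\cdots s_{iL},
\]
using the bits on the path from the root to $x$. This map is Lipschitz.

For $x,x'$ at distance $d\ge1$, the event $\rho(x)=\rho(x')$ depends only on the bits on the path between them. One of the two descending parts of this path has at least $d/2$ edges, so the event has probability at most $2^{-c'Ld/2}\le16^{-d}$. Each edge lies on at most $d2^{d-1}$ paths of length $d$, and
\[
\prod_{d\ge1}(1-8^{-d})^{d2^{d-1}}\ge1-\sum_{d\ge1}d2^{d-1}8^{-d}=\tfrac79>\tfrac12 .
\]
So the Lov\'asz local lemma \cite{AS} applies, with weight $8^{-d}$ for an event at distance $d$. It shows that the bits can be chosen to make $\rho$ injective up to any given depth. By compactness they can be chosen to make $\rho$ injective on $T$, and $G$ is not supramenable.\qed

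\end{document}
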